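\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\title[Unitary cohomology of $\SL_N(\Z)$]{The degrees of non-vanishing unitary cohomology of integral special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

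\begin{document}
\maketitle

\begin{abstract}
For every $N\geq 3$ we determine all degrees in which $\SL_N(\Z)$ has non-zero cohomology with coefficients in some unitary representation without invariant vectors. They are the degrees from the rank $N-1$ up to $\binom N2$, with at most ten explicit exceptions just above the rank. In degree $N-1$ an explicit finite-dimensional orthogonal representation suffices. This decides, for all $N$ and $q$, whether $\SL_N(\Z)$ has the degree-$q$ version of Kazhdan's property $T$, and whether it is $q$-Kazhdan.
\end{abstract}

\section{Introduction}

By the theorem of Delorme and Guichardet, Kazhdan's property $T$ is a vanishing statement for first cohomology with unitary coefficients. The same statement makes sense in every degree. As in Br\"uck--Hughes--Kielak--Mizerka \cite{BHKM}, we say that a group has property $(T_q)$ if its $q$th reduced cohomology vanishes for all unitary representations without non-zero invariant vectors. It is \emph{$q$-Kazhdan} \cite{DGLT} if its $q$th cohomology vanishes for all unitary representations. Both conditions concern the single degree $q$. The first is called $H_T^q$ in \cite{LN}, while Bader--Sauer \cite{BS} use the name $(T_q)$ for vanishing in all degrees up to $q$.

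Bader and Sauer proved that $\SL_N(\Z)$ has $(T_q)$ for $q\leq N-2$, that is, below the rank. The main theorem of \cite{BHKM}, obtained with a computer, is that $(T_{N-1})$ fails for $N\in\{3,4\}$, and that a finite-dimensional orthogonal representation witnesses the failure. We settle the question for all $N$ and all $q$. Put
\[
\cE=\{2,3,4,7,8,11,12,16,20,24\}.
\]
Call a degree $q$ \emph{exceptional} for $N$ if
\[
q-(N-1)\in\cE,\qquad q\leq 2N-6,\qquad (N,q)\neq(8,10).
\]
Let $\cD_N$ be the set of non-exceptional integers $q$ with $N-1\leq q\leq\binom N2$.

\begin{thm}\label{main}
Let $N\geq3$ and $q\geq0$.
\begin{enumerate}[(i)]
\item If $q\in\cD_N$, then $\bar H^q(\SL_N(\Z);V)\neq0$ for some unitary representation $V$ without non-zero invariant vectors.
\item If $q\notin\cD_N$, then $H^q(\SL_N(\Z);V)=0$ for every such $V$.
\item Let $\pi_N$ be the space of real functions of sum zero on $\mathbb F_2^N\setminus\{0\}$ if $N$ is even, and the space of odd real functions on $\mathbb F_3^N$ if $N$ is odd. This orthogonal representation has no non-zero invariant vectors, and $H^{N-1}(\SL_N(\Z);\pi_N)\neq0$.
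\end{enumerate}
In particular, $\SL_N(\Z)$ has property $(T_q)$ if and only if $q\notin\cD_N$.
\end{thm}

So vanishing stops at the rank, but for $N\geq7$ it resumes two degrees later. The exceptional degrees are $8$ for $N=7$, then $9$ for $N=8$, and $10,11,12$ for $N=9$. All ten occur once $N\geq29$. By Shapiro's lemma, (ii) also holds for subgroups of finite index.

The set $\cE$ comes from Borel's stable classes. Let $\cB$ be the set of sums of distinct elements of $\{5,9,13,\dots\}$, including $0$. The sums of $k\geq1$ elements are the integers that are congruent to $k$ modulo $4$ and at least $2k^2+3k$. It follows that
\begin{equation}\label{gaps}
\cE=\Z_{\geq0}\setminus(\cB+\{0,1\}).
\end{equation}

\begin{cor}\label{kazhdan}
Let $N\geq3$ and $1\leq q\leq\binom N2$. Then $\SL_N(\Z)$ is $q$-Kazhdan if and only if $q\notin\cD_N\cup\cB$.
\end{cor}

We compare this with earlier work. Below the rank, (ii) is \cite[Theorem A]{BS}, and above $\binom N2$ it is due to Borel--Serre \cite{BoSe}. For the Lie group $\SL_N(\R)$, irreducible coefficients are understood through Vogan--Zuckerman \cite{VZ}, and reducible ones are studied by Bader--Glasner--Gorfine--Sauer \cite{BGGS}. The difficulty is to pass to a non-uniform lattice. In \cite{BS} this is done using polynomial filling inequalities, which are available only below the rank. Coefficients with finite image can be treated by Franke's theory of automorphic forms \cite{Franke}, as in \cite{LS,Deng}, but that theory does not cover general unitary representations. We know of no earlier vanishing theorem for arbitrary unitary coefficients between the rank and $\binom N2$.

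Part (iii) is the most classical. Classes of degree $N-1$ on congruence subgroups are familiar from Eisenstein cocycles \cite{Sczech,BCG} and from the generalised modular symbols of Ash--Borel \cite{AB}, and our proof is a version of the latter construction. The representations that we use in the other degrees are infinite-dimensional. We do not determine which degrees can be realised in finite dimensions.

\medskip

The proof has three steps. First, following Borel and Franke, we represent cohomology classes by forms that are square-integrable for an exponential weight. We remove the weight gradually, using decay estimates in the style of Agmon \cite{Agmon}. What can obstruct this is a harmonic form attached to a unitary representation of a parabolic subgroup. Next, and this is the main point, we show that an obstruction of least weight is trivial on the unipotent radical. Its degree can then be read off from \cite{VZ}, which gives (ii). Finally, the same analysis shows that certain classes of $\SL_N(\R)$ survive on $\SL_N(\Z)$ well above the rank. Together with modular symbols, they fill all of $\cD_N$.

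\section{Computing cohomology with differential forms}

We write $G=\SL_N(\R)$, $K=\SO(N)$, $\Gamma=\SL_N(\Z)$ and $X=G/K$, with base point $o$. Hilbert spaces are separable, and $\prec$ denotes weak containment. The ultrapower argument of \cite{BS} lets us move between reduced and non-reduced cohomology.

\begin{lemma}\label{ultra}
Let $N\geq3$. If $H^q(\Gamma;V)\neq0$ for a unitary $V$ with $V^\Gamma=0$, then $\bar H^q(\Gamma;V')\neq0$ for a unitary $V'$ with $(V')^\Gamma=0$.
\end{lemma}

\begin{proof}
A free resolution of finite type gives a Laplacian in degree $q$, which is a matrix over the group ring. It is not invertible on $V$, so it has non-zero kernel on an ultrapower of $V$. By property $T$, the ultrapower has no non-zero invariant vectors. Let $V'$ be generated by the entries of a non-zero element of the kernel.
\end{proof}

\subsection{The canonical polygon}

Let $\fa\subset\R^N$ be the hyperplane of vectors with sum zero, identified with the traceless diagonal matrices. A vector is \emph{dominant} if its entries are non-increasing. Put $\rho=(\frac{N-1}2,\frac{N-3}2,\dots,\frac{1-N}2)$, and define $\varpi_k\in\fa$ by $\langle\lambda,\varpi_k\rangle=\lambda_1+\dots+\lambda_k$. For $\lambda\in\fa$, define a function on $X$ by
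\[
\beta_\lambda(uaK)=\langle\lambda,\log a\rangle,
\]
where $u$ is upper unitriangular and $a$ is positive diagonal.

\emph{Parabolic} will always mean block upper triangular, with $G$ itself allowed. An integer $0<k<N$ is a \emph{break} of a parabolic $P$ if $P$ preserves $\R^k$. Let $\fa_P\subset\fa$ consist of the vectors that are constant on the blocks, and let $\rho_P$ be the projection of $\rho$ to $\fa_P$. For $\lambda\in\fa_P$ the form $d\beta_\lambda$ is $P$-invariant, and $\chi_\lambda(p)=e^{\beta_\lambda(po)}$ is a character of $P$. We put $K_P=K\cap P$ and $\Gamma_P=\Gamma\cap P$.

A point $x=gK$ gives the norm $|v|_x=|g^{-1}v|$ on $\R^N$. Let $k\mapsto h_k(x)$ be the least concave function on $[0,N]$ lying above the points $(\operatorname{rk}A,-\log\vol_xA)$, where $A$ runs over the subgroups of $\Z^N$. Let $\mu(x)\in\fa$ be its vector of slopes, $\mu_k=h_k-h_{k-1}$. We use the following standard facts of reduction theory; see \cite{Grayson}.

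The map $\mu$ is $\Gamma$-invariant and Lipschitz, and its values are dominant. On a Siegel set, $\mu(uaK)=\log a+O(1)$. Hence $\mu$ is proper on $\Gamma\backslash X$, and
\begin{equation}\label{volume}
e^{c\langle\rho,\mu\rangle}\in L^2(\Gamma\backslash X)\quad\text{for }c<1.
\end{equation}
Wherever $\mu_k>\mu_{k+1}$, there is a unique subgroup of rank $k$ and least covolume. It is primitive, it is locally constant in $x$, and its covolume is $e^{-h_k}$. For different $k$ these subgroups are nested. Consequently, for every parabolic $P$,
\begin{equation}\label{cusp}
\{x\mid \mu_k(x)>\mu_{k+1}(x)\text{ for all breaks }k\text{ of }P\}=\bigsqcup_{\gamma\in\Gamma/\Gamma_P}\gamma X_P,
\end{equation}
where $X_P$ is open and $\Gamma_P$-invariant, and $h_k=\beta_{\varpi_k}$ on $X_P$ for all breaks $k$.

\subsection{Forms of moderate growth}

Let $V$ be a unitary representation of $\Gamma$. The $\Gamma$-equivariant $V$-valued forms on $X$ compute $H^*(\Gamma;V)$ together with its topology. One may use either smooth forms, or forms $\omega$ for which $\omega$ and $d\omega$ are locally square-integrable. A form has \emph{moderate growth} if $|\omega|\leq Ce^{C|\mu|}$ for some $C$. For finite-dimensional coefficients the next lemma goes back to Borel \cite{Borel}.

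\begin{lemma}\label{moderate}
Every class in $H^q(\Gamma;V)$ is represented by a smooth form of moderate growth. A smooth exact form of moderate growth has an equivariant primitive of moderate growth.
\end{lemma}

\begin{proof}
Give the Borel--Serre bordification $\bar X$ \cite{BoSe} a smooth $\Gamma$-invariant metric. It is covered by translates of the closure of a Siegel set, on which the entries of $u$ and the ratios $a_{i+1}/a_i$ are coordinates. In these coordinates one sees that the two metrics on $X$ agree up to a factor $Ce^{C|\mu|}$. One also sees that $|\mu|$ and $-\log\operatorname{dist}(\cdot,\partial\bar X)$ are bounded by affine functions of each other. So moderate growth means being bounded, in the new metric, by a negative power of the distance to the boundary.

Choose a $\Gamma$-invariant vector field $\zeta$ pointing strictly inwards along every boundary face, and let $\Phi_t$ be its forward flow. For $t\in[0,1]$ the embeddings $\Phi_t$ have uniformly bounded distortion, so they shrink the distance to the boundary by at most a bounded factor. Moreover $\Phi_1(\bar X)\subset X$. Hence $\Phi_1^*$ takes every smooth equivariant form to one of moderate growth, and $\omega\mapsto\int_0^1\Phi_t^*\iota_\zeta\omega\,dt$ preserves moderate growth. The latter operator is a chain homotopy between $\Phi_1^*$ and the identity. Both claims follow.
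\end{proof}

\subsection{The deformed complex}

For a closed subgroup $S\leq G$ and a unitary representation $V$ of $S$, consider the Hilbert space
\[
C^q(S,V)=\Hom_K\bigl(\Lambda^q(\mathfrak g/\mathfrak k),\Ind_S^GV\bigr),
\]
where $\Ind$ is unitary induction. Its elements are the $V$-valued $q$-forms on $X$ that are $S$-equivariant, up to the usual modular twist, and square-integrable modulo $S$.

Let $f$ be a Lipschitz function on $X$ with $df$ invariant under $S$. We use the Witten deformation
\[
d_f=e^{-f}\circ d\circ e^{f}=d+df\wedge,\qquad D_f=d_f+d_f^*.
\]
These operators behave as on a complete Riemannian manifold. Their weak and strong closures agree. The operator $D_f$ is self-adjoint, and its graph norm is equivalent to the first Sobolev norm; this follows from Kuga's lemma \cite[Chapter II]{BW}, since $D_f-D_0$ is bounded. The operator $D_f-D_{f'}$ has pointwise norm $|df-df'|$. For a bounded $S$-invariant Lipschitz function $v$, the commutator $[D_f,v]$ has pointwise norm $|dv|$. Finally,
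\begin{equation}\label{hodge}
\ker d_f=\ker D_f\oplus\overline{\im d_f},\qquad \ker d_f^*=(\im d_f)^\perp .
\end{equation}
Whenever we write $D_f\phi$, we assume that $\phi$ lies in the domain.

For $S\leq S'$, induction in stages gives $C^q(S,V)=C^q(S',\Ind_S^{S'}V)$. This respects $D_f$ if $df$ is $S'$-invariant.

\begin{lemma}\label{agmon}
Let $u\geq0$ be an $S$-invariant $\ell$-Lipschitz function. Suppose that $\|D_f\psi\|\geq c\|\psi\|$ for all $\psi\in C^q(S,V)$ supported in $\{u\geq r\}$, and let $0<\eps<c/\ell$. If $\phi\in C^q(S,V)$ and $e^{\eps u}D_f\phi$ is square-integrable, then so is $e^{\eps u}\phi$.
\end{lemma}

\begin{proof}
Let $v_n=\max(0,e^{\eps\min(u,n)}-e^{\eps r})$. Then $|dv_n|\leq\eps\ell(v_n+e^{\eps r})$. The hypothesis, applied to $v_n\phi$, gives
\[
(c-\eps\ell)\|v_n\phi\|\leq\|e^{\eps u}D_f\phi\|+\eps\ell e^{\eps r}\|\phi\|.
\]
Now let $n\to\infty$.
\end{proof}

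\section{A cochain complex for the cusps}

In this section $N\geq2$. A \emph{triple} $(P,\lambda,W)$ consists of a parabolic $P$, a dominant $\lambda\in\fa_P$, and a unitary representation $W$ of $P$. Its \emph{induced representation} is $\Ind_P^GW$. We write $d_\lambda$ and $D_\lambda$ for $d_{\beta_\lambda}$ and $D_{\beta_\lambda}$.

The triple is \emph{$q$-critical} if $C^q(P,W)$ contains a non-zero \emph{harmonic} element, that is, one killed by $D_\lambda$. It is \emph{reduced} if the blocks of $P$ are the level sets of $\lambda$, and $W$ is irreducible and trivial on the unipotent radical of $P$.

\subsection{Limits}

Since $P$ is transitive on $X$, evaluation at $o$ identifies $C^q(P,W)$ with $\Hom_{K_P}(\Lambda^q(\mathfrak p/\mathfrak k_P),W)$. So a cochain $\phi$ is a finite tuple of vectors $\phi^I\in W$. Under this identification, $d_\lambda$ is the relative Lie algebra differential for the module $W\otimes\chi_{\lambda+\rho_P}$.

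In particular $D_\lambda$ has the form $\sum_iA_i\otimes W(Y_i)+B_\lambda\otimes1$, with $Y_i\in\mathfrak p$ and with matrices $A_i$ and $B_\lambda$ that do not depend on $W$. By elliptic regularity, weak solutions of $D_\lambda\phi=0$ are smooth. Applying $W(\varphi)$ for $\varphi\in C_c^\infty(P)$, we see that harmonicity is expressed by countably many equations
\begin{equation}\label{equations}
\sum_IW(\varphi_I)\phi^I=0,\qquad\varphi_I\in C_c^\infty(P),
\end{equation}
which do not depend on $W$.

\begin{lemma}\label{limit}
Let $\lambda_n\to\lambda$ in $\fa_P$, and let $\phi_n\in C^q(P,W_n)$ be unit vectors with $D_{\lambda_n}\phi_n\to0$. Then there are $W\prec\bigoplus_nW_n$ and a unit vector $\phi\in C^q(P,W)$ with $D_\lambda\phi=0$. Along a subsequence, the matrix coefficients of the $\phi_n^I$ converge to those of the $\phi^I$.
\end{lemma}

\begin{proof}
We have $D_\lambda\phi_n\to0$, so the $\phi_n$ are bounded in the first Sobolev norm. Thus the orbit maps $p\mapsto W_n(p)\phi_n^I$ are uniformly Lipschitz. The sequences $(\phi_n^I)_n$ therefore generate a continuous representation $W$ inside the ultraproduct of the $W_n$. By equicontinuity, the matrix coefficients converge locally uniformly along the ultrafilter, and hence along a subsequence. This gives the weak containment, and the equations \eqref{equations} hold in the limit.
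\end{proof}

\subsection{Removing the unipotent radical}

Unipotent radicals have many representations, and these do produce critical triples. The next proposition shows that they produce no new degrees. The direction in which we move $\lambda$ is the destabilising direction of the Hilbert--Mumford--Kempf theory.

\begin{prop}\label{reduce}
Let $\Pi$ be a unitary representation of $G$. If some $q$-critical triple has its induced representation weakly contained in $\Pi$, then so does some reduced $q$-critical triple.
\end{prop}

\begin{proof}
Call a $q$-critical triple \emph{admissible} if its induced representation is weakly contained in $\Pi$. Induction preserves weak containment, and there are finitely many parabolics. So by Lemma~\ref{limit} there is an admissible triple with $|\lambda|$ minimal. By induction in stages, we may enlarge $P$ until its blocks are the level sets of $\lambda$. We fix this $P$ and this $\lambda$.

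It suffices to find an admissible $(P,\lambda,W)$ with $W$ trivial on the unipotent radical $U$. Indeed, the equations \eqref{equations} disintegrate, so a direct integral decomposition of $W$ then provides an irreducible one.

Let $E_1,\dots,E_t$ be the graded pieces of the flag of $P$. Order the blocks $\Hom(E_j,E_i)$, $i<j$, of $U$ by decreasing $j-i$. This gives a chain $1=U_0<U_1<\dots<U_s=U$ of normal subgroups of $P$, whose successive quotients are the single blocks. Let $l$ be maximal such that some admissible $(P,\lambda,W)$ is trivial on $U_l$. We suppose that $l<s$ and derive a contradiction.

The group $Z=U_{l+1}/U_l=\Hom(E_j,E_i)$ is abelian and normal in $P/U_l$. The group $P$ acts on its dual $\hat Z=\Hom(E_i,E_j)$ in the natural way and preserves ranks. Hence every unitary representation of $P/U_l$ is a direct sum of subrepresentations, each of whose $Z$-spectral measures is carried by the maps of a single rank. Among the admissible $W$ that are of a single rank $r$, choose one with $r$ minimal. The maximality of $l$ gives $r\geq1$.

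Let $P'\leq P$ be obtained by splitting off the last $r$ coordinates of $E_i$ and the first $r$ coordinates of $E_j$. Let $\nu\in\fa_{P'}$ be $-1$ on the former, $+1$ on the latter, and $0$ elsewhere. Put $S=\ker(\chi_\nu\colon P'\to\R_{>0})$. To a map $\psi\in\hat Z$ of rank $r$ assign its kernel, its image, and the isomorphism
\[
\Lambda^r(E_i/\ker\psi)\to\Lambda^r\im\psi
\]
taken up to sign. This defines a $P$-map from the rank $r$ locus to $P/S$. By Mackey's imprimitivity theorem, $W=\Ind_S^PW'$ for some $W'$, so $C^q(P,W)=C^q(S,W')$. The function $\beta_\nu$ is $S$-invariant. If $\psi$ maps to $pS$, then $\beta_\nu(p^{-1}o)=-\log\|\Lambda^r\psi\|$, as one sees by writing $p\in K_PP'$. Thus multiplication by $\beta_\nu$ acts on the vectors $\phi^I$ as the function $-\log\|\Lambda^r\psi\|$ of the spectral parameter $\psi$.

We claim that the hypothesis of Lemma~\ref{agmon} holds for $D_\lambda$ and $u=|\beta_\nu|$. If not, there are unit vectors $\phi_n$ with $D_\lambda\phi_n\to0$ whose spectral measures are carried by
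\[
\{\psi\mid\operatorname{rk}\psi=r,\ \bigl|\log\|\Lambda^r\psi\|\bigr|\geq n\}.
\]
Lemma~\ref{limit} gives a harmonic unit vector $\phi_\infty$ for a representation $W_\infty\prec W$, which is again trivial on $U_l$. By L\'evy's continuity theorem, the spectral measure of $\phi_\infty$ is a weak limit of those of the $\phi_n$. It therefore vanishes on the open sets $\{\operatorname{rk}\psi>r\}$ and $\{e^{-m}<\|\Lambda^r\psi\|<e^m\}$, and so it is carried by the maps of rank less than $r$. This contradicts the minimality of $r$, and the claim follows.

Now let $\phi\in C^q(P,W)$ be non-zero and harmonic. By Lemma~\ref{agmon}, both $e^{\pm\eps\beta_\nu}\phi$ are square-integrable for small $\eps>0$. Put $\lambda'=\lambda+\eps\nu$. Then
\[
d_{\lambda'}(e^{-\eps\beta_\nu}\phi)=0,\qquad
d_{\lambda'}^*(e^{\eps\beta_\nu}\phi)=0,\qquad
\langle e^{-\eps\beta_\nu}\phi,e^{\eps\beta_\nu}\phi\rangle=\|\phi\|^2\neq0.
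\]
By \eqref{hodge}, $D_{\lambda'}$ has non-zero kernel on $C^q(S,W')=C^q(P',\Ind_S^{P'}W')$. The values of $\lambda$ on the blocks of $P$ are strictly decreasing. So $\lambda'$ is dominant for small $\eps$, and $\langle\lambda,\nu\rangle<0$, whence $|\lambda'|<|\lambda|$. The triple $(P',\lambda',\Ind_S^{P'}W')$ has the same induced representation as $(P,\lambda,W)$, so it is admissible. This contradicts the minimality of $|\lambda|$.
\end{proof}

\subsection{The degrees of reduced triples}

The real cohomology of $\SU(n)/\SO(n)$ is an exterior algebra. It has generators in degrees $5,9,\dots,4\lfloor\frac{n-1}2\rfloor+1$, and one more in degree $n$ if $n$ is even \cite[Theorem III.6.7]{MT}. Let $\cB_n$ be the set of degrees in which it is non-zero. Then
\begin{equation}\label{Bn}
\cB\cap[0,2n-3]\subset\cB_n\subset\cB\cup(n+\cB).
\end{equation}

A \emph{string} of length $m$ is a set $\{c+1,\dots,c+m\}$ of real numbers. We need the classification of cohomological representations in the following form.

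\begin{thm}[Vogan--Zuckerman \cite{VZ}, Speh \cite{Speh}]\label{VZ}
Let $\sigma$ be an irreducible unitary representation of $\SL_n(\R)$, and $M$ an irreducible finite-dimensional one, with $H^*(\mathfrak{sl}_n,\SO(n);\sigma\otimes M)\neq0$. Then there is a decomposition $n=m_0+2m_1+\dots+2m_s$, with $m_0\geq0$ and $m_1,\dots,m_s\geq1$, for which the following hold.
\begin{enumerate}[(a)]
\item The infinitesimal character of $M$, viewed as a set of $n$ numbers with sum zero, is the disjoint union of strings $I_0=-I_0$ and $\pm I_1,\dots,\pm I_s$, where $|I_i|=m_i$. If $s=0$, then $\sigma$ is trivial.
\item The cohomology is that of the compact dual symmetric space of $L_\sigma=\mathrm S\bigl(\GL_{m_0}(\R)\times\prod_{i\geq1}\GL_{m_i}(\C)\bigr)$, shifted up by half the difference of the dimensions of the symmetric spaces of $\SL_n(\R)$ and $L_\sigma$.
\item For trivial $M$ every decomposition occurs. If moreover $s,m_0>0$, then $\sigma$ is unitarily induced from the stabiliser of an $(n-m_0)$-plane, from a representation that is trivial on the pointwise stabiliser.
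\end{enumerate}
\end{thm}

If $m_0>0$, the compact dual in (b) has the real cohomology of $\SU(m_0)/\SO(m_0)\times\prod_{i\geq1}\mathrm U(m_i)$. With $o_0=m_0$ and $o_i=2m_i$ for $i\geq1$, the shift in (b) equals
\begin{equation}\label{shift}
\sum_{i\geq1}\binom{m_i+1}2+\frac12\sum_{0\leq i<j}o_io_j.
\end{equation}
We write $\sigma(m_1,\dots,m_s)$ for a representation as in (c).

The proof below is the count of tilings of $\rho$ that is customary in Eisenstein cohomology; compare \cite{Deng}.

\begin{prop}\label{degrees}
Let $(P,\lambda,W)$ be reduced and $q$-critical. Then either
\begin{enumerate}
\item[(0)] $P=G$, the representation $W$ is trivial, and $q\in\cB_N$,
\end{enumerate}
or $q\geq N-1$. If $N\geq7$, $q\leq2N-6$, and \textup{(0)} fails, then one of the following holds:
\begin{enumerate}
\item[(1)] $P$ has two blocks, of sizes $1$ and $N-1$, and $W$ is a character;
\item[(2)] $P=G$ and $W=\sigma(1)$;
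\item[(3)] $(N,q)=(8,10)$.
\end{enumerate}
In cases \textup{(1)} and \textup{(2)} we have $q-(N-1)\in\cB+\{0,1\}$.
\end{prop}

\begin{proof}
Write $P=LU$. A harmonic cochain is orthogonal to the coboundaries, so $H^q(\mathfrak p,K_P;W\otimes\chi_{\lambda+\rho_P})\neq0$. We apply the Hochschild--Serre spectral sequence and Kostant's theorem, as in \cite[III.3]{BW}. They give a permutation $w$, with $w\rho$ decreasing on each block, such that
\[
H^{q-\ell(w)}(\mathfrak l,K_P;W\otimes\chi_{\lambda+\rho_P}\otimes M_{w\rho-\rho})\neq0.
\]
Here $M_{w\rho-\rho}$ is the $L$-module of highest weight $w\rho-\rho$.

Let $S_i$ be the set of entries of $-w\rho$ in the $i$th block. The $S_i$ partition the string of entries of $\rho$, and
\[
\ell(w)=\#\{(x,y)\mid x\in S_i,\ y\in S_j,\ i<j,\ x>y\}.
\]
The centre $\fa_P$ must act trivially on the coefficients. Hence the mean of $S_i$ is the value $\lambda^{(i)}$ of $\lambda$ on the $i$th block, and these means are strictly decreasing.

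Now restrict to the identity component of $L$, and apply the K\"unneth formula and Theorem~\ref{VZ} to its factors. Each $S_i$ is cut into \emph{parts} that are symmetric about $\lambda^{(i)}$. A part is a \emph{single} string, of which $S_i$ has at most one, or a \emph{pair} of strings of equal length. Moreover $q=R+j$, where $R$ is $\ell(w)$ plus the sum of the shifts \eqref{shift}, and $j$ is a degree occurring in the tensor product of $\Lambda^*\fa_P^*$ with the cohomologies of the compact duals.

A pair of strings of length $m$ contributes $\binom{m+1}2$ to $R$. Two parts $O,O'$ in the same block contribute $|O||O'|/2$. Suppose that $O\subset S_i$ and $O'\subset S_{i'}$ with $i<i'$. Reflect $x\in O$ and $y\in O'$ about the respective centres to get $x'$ and $y'$. Then $(x-y)+(x'-y')>0$, so these two parts contribute at least $|O||O'|/2$ to $\ell(w)$. They contribute $|O||O'|$ if one lies entirely above the other, which is always so for two single strings.

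Let $2u$ be the total size of the pairs, and let $c=\sum|O||O'|$, summed over unordered couples of distinct single strings. We obtain
\[
R\geq R_0+c,\qquad\text{where }R_0=\binom{u+1}2+u(N-2u).
\]
Note that
\[
R_0-(N-1)=(u-1)\Bigl(N-\frac{3u+2}2\Bigr),\quad
R_0-(2N-5)=(u-2)\Bigl(N-\frac{3u+5}2\Bigr).
\]

\emph{The case $u=0$.} If there is only one string, we are in case (0). Otherwise $c\geq N-1$. Moreover $c\geq2N-4$ unless there are exactly two strings, of lengths $1$ and $N-1$. That is case (1), with $R=N-1$ and $j\in\{0,1\}+\cB_{N-1}$.

\emph{The case $u=1$.} Here $R\geq N-1+c$. If there are several single strings, then $c\geq N-3$, so $R\geq2N-4$. Suppose that there is one single string. If the pair lies on one side of it, then the two parts have different centres and $R\geq2N-4$. Otherwise they have the same centre, and so lie in the same block. That is case (2), with $R=N-1$ and $j\in\{0,1\}+\cB_{N-2}$.

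\emph{The case $u\geq2$.} Since $N\geq2u$, we have $R_0\geq N-1$. Also $R_0\geq2N-5$ unless $(N,u)$ is $(6,3)$ or $(8,4)$. For $(8,4)$ we have $R_0=10=2N-6$, which leads to case (3).

Finally, in cases (1) and (2) we have $j\leq N-5$, so $j\in\cB+\{0,1\}$ by \eqref{Bn}.
\end{proof}

\subsection{Large weights}

For non-vanishing we shall also need to control the triples for which $\lambda$ is not smaller than $\rho$. The computation is of the kind used by Donnelly--Xavier \cite{DX}.

\begin{lemma}\label{large}
Let $(P,\lambda,W)$ be $q$-critical, and suppose that $\langle\lambda,\varpi_i\rangle\geq\langle\rho,\varpi_i\rangle$ for some $0<i<N$. Then there are $1\leq k\leq N/2$, a diagonal block $G'\cong\SL_{N-k}(\R)$, and a $j$-critical triple $(P\cap G',\lambda',W|_{P\cap G'})$ for $G'$, where
\[
0\leq q-k(N-k)-j\leq\binom{k+1}2 .
\]
\end{lemma}

\begin{proof}
As a function of $i\in[0,N]$, the quantity $\langle\lambda,\varpi_i\rangle$ is linear between consecutive breaks of $P$, whereas $\langle\rho,\varpi_i\rangle=i(N-i)/2$ is strictly concave. We may therefore assume that $i$ is a break. Let $L_iU_i\supset P$ be the stabiliser of $\R^i$. Put $n=\dim U_i=i(N-i)$ and $Y=\varpi_i\in\mathfrak p$. The element $Y$ centralises $L_i$ and acts as the identity on $\mathfrak u_i$.

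Let $\phi\neq0$ be harmonic, and let $\phi_a$ be its component of degree $a$ in $\mathfrak u_i^*$. By Cartan's formula, $d_\lambda\iota_Y+\iota_Yd_\lambda$ acts in this degree as $W(Y)+\langle\lambda+\rho_P,Y\rangle-a$. As $W(Y)$ is skew-adjoint,
\[
0=\operatorname{Re}\langle(d_\lambda\iota_Y+\iota_Yd_\lambda)\phi,\phi\rangle
=\sum_{a=0}^n\Bigl(\langle\lambda,Y\rangle+\frac n2-a\Bigr)\|\phi_a\|^2.
\]
Since $\langle\lambda,Y\rangle\geq n/2$, this forces $\phi=\phi_n$.

The cochains of top degree in $\mathfrak u_i^*$ form a subcomplex. It is the complex of $P\cap L_i$ with coefficients $W\otimes\chi_{\lambda+\rho_P}\otimes\Lambda^n\mathfrak u_i^*$, shifted by $n$, and $\phi$ is harmonic in it. Let $k=\min(i,N-i)$, and let $G'$ be the factor $\SL_{N-k}(\R)$ of $L_i$. Up to finite index, $P\cap L_i$ is the direct product of $P\cap G'$ with a group that acts transitively on a symmetric space of dimension $\binom{k+1}2$. On $P\cap G'$ the twisting character is $\chi_{\lambda'+\rho_{P\cap G'}}$, where $\lambda'$ is the projection of $\lambda$ and is dominant.

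The operator $D$ of the product is the sum of the operators of the two factors, and these anticommute. So $\phi$ is killed by each of them. A non-zero coordinate of $\phi$ with respect to the exterior algebra of the second factor is the required harmonic cochain.
\end{proof}

\section{Cohomology with unitary coefficients}

From now on $N\geq3$. Let $F$ be a permutation-invariant norm on $\fa$ that is smooth away from $0$, and put $f=F\circ\mu$. By symmetry and convexity, the gradient $\nabla F(y)$ at a dominant $y\neq0$ is dominant, and is constant on the level sets of $y$.

\begin{lemma}\label{infinity}
Let $V$ be a unitary representation of $\Gamma$, and $J\subset[0,\infty)$ a compact interval. Suppose that there is no $q$-critical triple $(P,T\nabla F(y),W)$ with $P\neq G$, $T\in J$, $y\neq0$ dominant, and $W\prec\Ind_{\Gamma_P}^PV$. Then the following holds for all sufficiently small $\eps>0$. If $T\in J$, $\phi\in C^q(\Gamma,V)$, and $e^{\eps f}D_{Tf}\phi$ is square-integrable, then so is $e^{\eps f}\phi$.
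\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{agmon} for $u=f$, uniformly in $T\in J$. If it fails, there are $T_n\to T$ in $J$ and unit vectors $\phi_n$, supported in $\{|\mu|\geq n\}$, with $D_{T_nf}\phi_n\to0$.

Let $(\kappa_i)$ be the lattice translates of a smooth compactly supported function on $\fa$, with $\sum_i\kappa_i^2=1$. Put $v_i=\kappa_i(\mu/\sqrt n)$. Then $\sum_i\|v_i\phi_n\|^2=1$ and
\[
\sum_i\|D_{T_nf}(v_i\phi_n)\|^2\leq2\|D_{T_nf}\phi_n\|^2+O(1/n).
\]
Replacing $\phi_n$ by a multiple of a suitable $v_i\phi_n$, we may assume that $|\mu-y_n|=O(\sqrt n)$ on its support, for some dominant $y_n$ with $|y_n|\geq n$. Pass to a subsequence on which $y_n/|y_n|\to y$. Let $P\neq G$ be the parabolic whose blocks are the level sets of $y$, and let $\lambda=T\nabla F(y)\in\fa_P$.

For large $n$, the support of $\phi_n$ lies in the set \eqref{cusp}. Restricting to $X_P$ and extending by zero, we regard $\phi_n$ as a unit vector in
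\[
C^q(\Gamma_P,V)=C^q(P,\Ind_{\Gamma_P}^PV).
\]
Almost everywhere,
\[
T_n\,df=\sum_kT_n\bigl(\nabla F(\mu)_k-\nabla F(\mu)_{k+1}\bigr)\,dh_k.
\]
On the support of $\phi_n$ the coefficients converge uniformly to $\lambda_k-\lambda_{k+1}$. This limit is zero unless $k$ is a break, and for breaks $h_k=\beta_{\varpi_k}$ on $X_P$. So $T_n\,df-d\beta_\lambda\to0$ uniformly on the supports, and $D_\lambda\phi_n\to0$. Lemma~\ref{limit} now gives a triple of the excluded kind.
\end{proof}

\begin{prop}\label{L2}
Let $q\leq\binom N2$ with $q\notin\cD_N$, and let $V$ be any unitary representation of $\Gamma$. Then every class in $\bar H^q(\Gamma;V)$ is represented by a $G$-invariant form with values in $V^\Gamma$.
\end{prop}

\begin{proof}
We first claim that every $q$-critical triple has a non-zero invariant vector in its induced representation. Call that representation $\Pi$, and take a reduced triple as in Proposition~\ref{reduce}. Either $q<N-1$ or $q$ is exceptional, and in the latter case $N\geq7$. By Proposition~\ref{degrees} and \eqref{gaps}, the reduced triple is of type (0). So $\Pi$ weakly contains the trivial representation, and the claim follows from property $T$ of $G$.

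For $P\neq G$ there is no finite invariant measure on $G/P$, so representations induced from $P$ have no non-zero invariant vectors. Hence there are no $q$-critical triples with $P\neq G$, and Lemma~\ref{infinity} applies to the Euclidean norm $F$ and every $J$.

By Lemma~\ref{moderate}, a given class is represented by a closed form $\omega$ with $e^{-T_1f}\omega\in L^2$ for some $T_1>0$. Let $\eps$ be given by Lemma~\ref{infinity} for $J=[0,T_1]$. Suppose that $T\in J$ and $e^{-Tf}\omega\in L^2$. This form is $d_{Tf}$-closed; let $\phi$ be its projection to $\ker D_{Tf}$. By \eqref{hodge}, $\omega-e^{Tf}\phi$ is a limit of exact forms in $L^2_{\mathrm{loc}}$. So $\omega'=e^{Tf}\phi$ represents the same reduced class, and Lemma~\ref{infinity} gives $e^{-(T-\eps)f}\omega'\in L^2$.

After finitely many steps we reach a square-integrable representative. A last projection puts it in the kernel of $D_0$ on $C^q(G,\Ind_\Gamma^GV)$. By the claim, its component orthogonal to $(\Ind_\Gamma^GV)^G=V^\Gamma$ is zero.
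\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
For $q\leq\binom N2$, combine Proposition~\ref{L2} with Lemma~\ref{ultra}. For larger $q$, use that $\binom N2$ is the virtual cohomological dimension of $\Gamma$ \cite{BoSe}.
\end{proof}

\section{Nontriviality of cohomology}

\subsection{Modular symbols}

Let $U\cong\R^{N-1}$ be the unipotent radical of the stabiliser of the line $\R e_1$, and put $U_\Z=U\cap\Gamma$. The stabiliser of the vector $e_1$ in $\Gamma$ is $Q=U_\Z\rtimes\Lambda$, where $\Lambda=\SL_{N-1}(\Z)$. The cosets $\gamma\Lambda\in\Gamma/\Lambda$ correspond to the pairs $(v,\xi)=\gamma(e_1,e_1^*)$ of an integral vector and an integral covector with $\xi(v)=1$.

We have $|e_1|_x|e_1^*|_x\geq1$, with equality exactly on the contractible submanifold
\[
Y=\{x\in X\mid e_1\perp_xe_2,\dots,e_N\}.
\]
The projection $p\colon X=U\times Y\to Y$ is an oriented $\Lambda$-equivariant vector bundle. Given $0<\delta\leq1$, choose a $\Lambda$-invariant Thom form $\theta$ supported in the disc bundle $\{|e_1|_x|e_1^*|_x\leq1+\delta\}$. On a compact subset of $X$, the lengths of non-zero integral vectors and covectors are bounded below. So only finitely many pairs satisfy $|v|_x|\xi|_x\leq2$ somewhere on it.

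Let $\alpha$ be a closed $\Lambda$-equivariant $q$-form on $Y$ with values in a representation of $\Gamma$. By the last remark,
\[
\omega(\alpha)=\sum_{\gamma\in\Gamma/\Lambda}\gamma\cdot(\theta\wedge p^*\alpha)
\]
is a locally finite sum. It is a closed $\Gamma$-equivariant form of degree $q+N-1$.

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Since $\Gamma$ is transitive on the non-zero vectors modulo $2$ and modulo $3$, the representation $\pi_N$ has no non-zero invariant vectors. Let $z\neq0$ be the orthogonal projection to $\pi_N$ of the indicator function of $e_1$. It is fixed by $Q$, and $s=\operatorname{diag}(-1,-1,1,\dots,1)$ sends it to $(-1)^Nz$. Let $\alpha$ be the constant $0$-form $z$.

Choose $y\in Y$ such that the quotient lattice $\Z^N/\Z e_1$ is orthogonally indecomposable, and all its non-zero vectors are longer than $e_1$. At every point of $Uy$, the shortest non-zero vectors of $\Z^N$ are $\pm e_1$. Suppose that $\Z^N=\Z v\oplus\ker\xi$ is an orthogonal splitting at such a point. Then $e_1$ lies in one of the summands. If it lay in $\ker\xi$, the quotient lattice would decompose, as $N\geq3$. So $v=\pm e_1$.

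The torus $U_\Z\backslash Uy$ is compact. Hence, for small $\delta$, only the terms of $\omega(\alpha)$ with $v=\pm e_1$ have support meeting $Uy$. We integrate the $U_\Z$-invariant form $\langle\omega(\alpha),z\rangle$ over this torus. The terms with $v=e_1$ unfold to $\|z\|^2\int_{Uy}\theta=\|z\|^2$. The terms with $v=-e_1$ are their translates by $s$. Since $s$ acts on $U$ with determinant $(-1)^N$, they also contribute $\|z\|^2$. The integral is non-zero, so $\omega(\alpha)$ is not exact.
\end{proof}

\begin{lemma}\label{step}
Let $V$ be a unitary representation of $\SL_{N-1}(\Z)$ with $H^q(\SL_{N-1}(\Z);V)\neq0$. Then $H^{q+N-1}(\Gamma;V')\neq0$ for some unitary $V'$ with $(V')^\Gamma=0$.
\end{lemma}

\begin{proof}
Let $U_\Z$ act trivially on $V$, and put $V'=\Ind_Q^\Gamma V\supset V$. As $Q$ has infinite index, $(V')^\Gamma=0$. Let $\alpha$ be a $V$-valued form on $Y$ representing a non-zero class. The orthogonal projection $V'\to V$ is $Q$-equivariant and sends $\omega(\alpha)$ to $\sum_{u\in U_\Z}(u\cdot\theta)\wedge p^*\alpha$. Integration along the fibres of $U_\Z\backslash X\to Y$ sends this to $\pm\alpha$. Both operations preserve exactness, so $\omega(\alpha)$ is not exact.
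\end{proof}

\subsection{Restriction from the Lie group}

Let $\sigma$ be a unitary representation of $G$. A harmonic element of $C^q(G,\sigma)$ is a closed and coclosed $G$-equivariant form $\omega$ on $X$, of constant pointwise norm. It defines a class in $H^q(\Gamma;\sigma)$. The following criterion ends with the integration by parts that Borel used for trivial coefficients \cite{Borel}.

\begin{prop}\label{restriction}
Suppose that $\omega\neq0$ but its class in $H^q(\Gamma;\sigma)$ is zero. Then there are $1\leq k\leq N/2$ and $j\geq0$ with
\[
0\leq q-1-k(N-k)-j\leq\binom{k+1}2,
\]
a diagonal block $G'\cong\SL_{N-k}(\R)$, and a reduced $j$-critical triple for $G'$ whose induced representation is weakly contained in $\sigma|_{G'}\otimes\tau$ for some unitary representation $\tau$ of $G'$.
\end{prop}

\begin{proof}
Suppose that there is no such triple. Let $\Sigma$ be the set of all $\lambda$ that occur in a $(q-1)$-critical triple $(P,\lambda,W)$ with
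\[
W\prec\Ind_{\Gamma_P}^P\sigma=\sigma|_P\otimes\Ind_{\Gamma_P}^P1.
\]
For such a $W$, the representation $\Ind_{P\cap G'}^{G'}(W|_{P\cap G'})$ is weakly contained in one of the form $\sigma|_{G'}\otimes\tau$. So Lemma~\ref{large} and Proposition~\ref{reduce} show that $\langle\lambda,\varpi_i\rangle<\langle\rho,\varpi_i\rangle$ for all $\lambda\in\Sigma$ and all $0<i<N$.

In particular $\Sigma$ is bounded, and it is closed by Lemma~\ref{limit}. Dominant vectors are non-negative combinations of the $\varpi_i$. Hence there is $0<\delta<1/2$ with
\[
\langle\lambda,y\rangle\leq(1-2\delta)\langle\rho,y\rangle\qquad\text{for all }\lambda\in\Sigma\text{ and all dominant }y.
\]
Consider the norm
\[
F(y)=(1-\delta)\Bigl(\frac1{N!}\sum_{w}\langle w\rho,y\rangle^{2m}\Bigr)^{1/2m},
\]
where $w$ runs over all permutations. For large $m$ and all dominant $y\neq0$,
\[
(1-2\delta)\langle\rho,y\rangle<F(y)\leq(1-\delta)\langle\rho,y\rangle.
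\]
As $\langle\nabla F(y),y\rangle=F(y)$, we have $T\nabla F(y)\notin\Sigma$ for all $T\geq1$. So Lemma~\ref{infinity} applies in degree $q-1$, with $f=F\circ\mu$ and any $J=[1,T_1]$. Also $e^f\in L^2(\Gamma\backslash X)$ by \eqref{volume}.

By Lemma~\ref{moderate}, $\omega=d\eta$ with $e^{-T_1f}\eta\in L^2$ for some $T_1\geq1$. Take $\eps\leq1$ as in Lemma~\ref{infinity}. Suppose that $T\in J$ and $e^{-Tf}\eta\in L^2$, and let $\phi$ be the projection of $e^{-Tf}\eta$ to $(\ker d_{Tf})^\perp$. Then $d_{Tf}^*\phi=0$ and $D_{Tf}\phi=e^{-Tf}\omega$. Since $\omega$ is bounded, Lemma~\ref{infinity} shows that the new primitive $\eta'=e^{Tf}\phi$ satisfies $e^{-(T-\eps)f}\eta'\in L^2$.

After finitely many steps we get a primitive $\eta$ with $e^{-f}\eta\in L^2$. By Cauchy--Schwarz, $\eta$ is integrable on $\Gamma\backslash X$. Take compactly supported functions $v_n\nearrow1$ on $\Gamma\backslash X$ with $|dv_n|\leq1/n$. Since $d^*\omega=0$,
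\[
\int v_n|\omega|^2=\int\langle\eta,d^*(v_n\omega)\rangle=O(1/n).
\]
Thus $\omega=0$, a contradiction.
\end{proof}

To exclude the triples of Proposition~\ref{restriction} in higher degrees, we restrict further to a diagonal block $\SL_4(\R)$.

\begin{lemma}\label{tempered}
Let $1\leq r\leq\min(4,n-4)$. Let $\Pi$ be a representation of $\SL_n(\R)$ that is unitarily induced from the stabiliser of an $r$-plane, from a non-zero representation that is trivial on the pointwise stabiliser. Then $\Pi|_{\SL_4(\R)}$ is tempered if $r=4$, and is not tempered if $r\leq2$.
\end{lemma}

\begin{proof}
Almost every $r$-plane in $\R^4\oplus\R^{n-4}$ is the graph of a linear map $E\to\R^4$, for an $r$-plane $E\subset\R^{n-4}$. A measurable choice of bases of the planes $E$ gives an $\SL_4(\R)$-equivariant choice of bases of the graphs. This trivialises the inducing bundle, so $\Pi|_{\SL_4(\R)}$ is a multiple of $L^2(\R^{4\times r})$.

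For $r=4$ this is a multiple of the regular representation. In general, the normalised Gaussian is $\SO(4)$-fixed, and its matrix coefficient at $\operatorname{diag}(e^t,1,1,e^{-t})$ is $(\cosh t)^{-r}$. In a tempered representation such a coefficient is bounded by Harish-Chandra's function \cite{CHH}, which is $O(t^Ce^{-3t})$ here. This bound fails for $r\leq2$.
\end{proof}

\subsection{Filling all degrees}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
By Lemma~\ref{ultra} it suffices to find non-zero non-reduced cohomology. We use induction on $N$. The virtually free group $\SL_2(\Z)$ has unitary cohomology in degrees $0$ and $1$, so Lemma~\ref{step} settles $N=3$.

Let $N\geq4$. The set $\cD_{N-1}$ contains $N-2$, $N-1$, and every integer from $\max(N-2,2N-7)$ to $\binom{N-1}2$. So Lemma~\ref{step} gives the degrees $2N-3$ and $2N-2$, and all degrees from $\max(2N-3,3N-8)$ to $\binom N2$. Two ranges remain. In both we restrict a non-trivial irreducible representation $\sigma$ of $G$ to $\Gamma$. By the Howe--Moore theorem, the matrix coefficients of $\sigma$ vanish at infinity, so $\sigma^\Gamma=0$.

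By Theorem~\ref{VZ} and \eqref{shift}, the following representations have harmonic cochains in the degrees shown:
\[
\begin{array}{ll}
\sigma(1): & N-1+\{0,1\}+\cB_{N-2},\\
\sigma(2): & 2N-5+\{0,1,3,4\}+\cB_{N-4},\\
\sigma(1,1): & 2N-4+\{0,1,2\}+\cB_{N-4}.
\end{array}
\]
For $N=4$, only the lowest degree is asserted in the last two lines. For $N=8$, the representation $\sigma(4)$ has a harmonic cochain in degree $10$.

\emph{The range $q\leq2N-4$.} By \eqref{gaps} and \eqref{Bn}, every $q\in\cD_N$ in this range occurs for one of these representations $\sigma$. Suppose that the class vanishes on $\Gamma$. In Proposition~\ref{restriction} we must have $k=1$ and $j\leq N-4$. By Proposition~\ref{degrees} for $G'\cong\SL_{N-1}(\R)$, the triple is of type (0). So $\sigma|_{G'}\otimes\tau$ weakly contains the trivial representation, and it has a non-zero invariant vector by property $T$. Then $\sigma|_{G'}$ has a non-zero finite-dimensional subrepresentation, contradicting Howe--Moore.

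\emph{The range $2N-1\leq q\leq3N-9$.} Here $N\geq8$. Write $q-(2N-5)=b+i$ with $b\in\{0,5,9,13,\dots\}$ and $0\leq i\leq4$. Since $b\leq N-4$, we have $b\in\cB_{N-4}$. So $q$ occurs for $\sigma=\sigma(2)$ if $i\neq2$, and for $\sigma=\sigma(1,1)$ if $i=2$. By Theorem~\ref{VZ}(c) and Lemma~\ref{tempered}, $\sigma$ is tempered on every block $\SL_4(\R)$.

Suppose that the class vanishes on $\Gamma$, and let $\Pi$ be the induced representation of the triple given by Proposition~\ref{restriction}. Temperedness passes to tensor products with arbitrary unitary representations, and to weakly contained representations. So $\Pi$ is tempered on a block $\SL_4(\R)\leq G'$.

On the other hand $k(N-k)\leq3N-10$, so $k\leq2$. If $k=2$, then $j\leq N-6$, and the triple is of type (0). If $k=1$, then $j\leq2(N-1)-7$ with $N-1\geq7$, and the triple is of type (0), (1) or (2). In type (0), $\Pi$ is trivial and hence not tempered. In types (1) and (2), Lemma~\ref{tempered} applies with $r=1$ and $r=2$ respectively, after an inverse transpose if necessary. It shows that $\Pi$ is not tempered on $\SL_4(\R)$. This contradiction completes the proof.
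\end{proof}

\subsection{Trivial coefficients}

\begin{proof}[Proof of Corollary~\ref{kazhdan}]
Split a unitary representation into its invariant vectors and their complement. By Theorem~\ref{main}, $\Gamma$ is $q$-Kazhdan if and only if $q\notin\cD_N$ and $H^q(\Gamma;\C)=0$. So let $q\leq\binom N2$ with $q\notin\cD_N$. We must show that $H^q(\Gamma;\C)\neq0$ exactly when $q\in\cB$.

If $H^q(\Gamma;\C)\neq0$, then $q\in\cB_N$ by Proposition~\ref{L2}. By \eqref{gaps} we have $q\notin N+\cB$, so $q\in\cB$ by \eqref{Bn}.

Conversely, let $q\in\cB$. Let $\omega$ be a product of total degree $q$ of distinct invariant forms $\operatorname{tr}(x^{-1}dx)^{4i+1}$, $i\geq1$, where $x$ is a positive definite matrix. These forms are the generators of degrees $5,9,\dots$ above, and they are compatible with restriction to diagonal blocks. If $q\leq N-2$, then $\omega\neq0$, and no $k$ satisfies the inequality in Proposition~\ref{restriction}. So $\omega$ is not exact on $\Gamma$.

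Otherwise $q=N-1+e$ with $e\in\cE$ and $q\leq2N-6$. Then $\omega$ is still non-zero on the symmetric space of $\SL_{N-1}(\R)$. If it were exact on $\Gamma$, it would be exact on $\SL_{N-1}(\Z)$. Proposition~\ref{restriction} for $\SL_{N-1}$ would then give $k=1$ and a reduced $j$-critical triple for $\SL_{N-2}(\R)$ with $j\in\{e-1,e\}$. As $j\leq N-5$, Proposition~\ref{degrees} and \eqref{Bn} would give $j\in\cB$. Then $e\in\cB+\{0,1\}$, contradicting \eqref{gaps}.
\end{proof}

\end{document}
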